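\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bD}{\mathbf{D}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
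\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}

\title{The motive of a manifold with a weak Fano model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a projective manifold such that $\PP(T_M)$ is of Fano type, for example a manifold whose canonical extension has a weak Fano model. We show that the diagonal of $M$ decomposes in integral $K$-theory. In particular the rational Chow ring of $M$ is isomorphic to its cohomology ring.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $M$ be a complex projective manifold. A K\"ahler class on $M$ defines a non-split extension
$$0\to\sO_M\to V\to T_M\to 0$$
and hence an affine bundle $Z_M=\PP(V)\setminus\PP(T_M)$, the canonical extension of Greb and Wong \cite{GW20}. One expects $Z_M$ to be affine only if $M$ is rational homogeneous, and H\"oring and Peternell proved this for Fano threefolds \cite{HP22}. For the hardest case, the quintic del Pezzo threefold $V_5$, they introduced \emph{weak Fano models}: sequences of antiflips after which the anticanonical divisors of $\PP(V)$ and $\PP(T_M)$ become nef and big \cite[Defn.1.4]{HP22}. If such a model exists, then $\PP(T_M)$ is a small modification of a terminal weak Fano variety. It is therefore \emph{of Fano type}, i.e.\ it carries a klt boundary $\Delta$ with $-(K+\Delta)$ ample.

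Which manifolds have this property? If no antiflip is needed, then $T_M$ is nef and big, and we are in the setting of the Campana--Peternell conjecture \cite{CP91}, a proof of which was recently announced by Jiang and Li \cite{JL26}. With antiflips the class is much larger. Fu and Liu \cite{FL24} showed that $\PP(T_M)$ is of Fano type for all toric manifolds and for many horospherical ones. They also showed that this condition always forces $M$ to be of Fano type. This controls the holomorphic forms and the zero-cycles on $M$, but not the rest of its cohomology or Chow ring. We determine both, in every dimension and without any assumption on the Picard number or the automorphism group.

\begin{theorem}\label{thm:main}
Let $M$ be a projective manifold such that $\PP(T_M)$ is of Fano type. Then there are finitely many classes $a_i,b_i\in K_0(M)$ such that the diagonal satisfies
$$[\sO_{\Delta_M}]=\sum_i a_i\boxtimes b_i\quad\text{in } K_0(M\times M).$$
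In particular this holds if a canonical extension of $M$ has a weak Fano model.
\end{theorem}

Thus algebraic cycles on $M$ behave as they do on a rational homogeneous space:

\begin{corollary}\label{cor:main}
Let $M$ be a projective manifold such that $\PP(T_M)$ is of Fano type.
\begin{enumerate}
\item[(a)] The group $K_0(M)$ is free of finite rank and maps isomorphically onto the topological $K$-group $K^0_{\rm top}(M)$. Moreover $K^1_{\rm top}(M)=0$.
\item[(b)] The rational Chow motive of $M$ is a sum of powers of the Lefschetz motive, and the cycle map $CH^*(M)_\Q\to H^*(M,\Q)$ is an isomorphism.
\item[(c)] We have $H^{p,q}(M)=0$ for $p\neq q$, and the Hodge conjecture holds for $M$.
\end{enumerate}
\end{corollary}

H\"oring and Peternell observed that a weak Fano model makes $T_M$ big and nef in codimension one, and asked for a description of the manifolds with this weaker property \cite[Problem 1.6]{HP22}. The two conditions turn out to be far apart.

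\begin{corollary}\label{cor:example}
Every projective manifold is dominated by a projective manifold whose tangent bundle is big and nef in codimension one. There are Fano manifolds with such a tangent bundle for which no canonical extension has a weak Fano model.
\end{corollary}

\subsection{A general strategy}
Let $U=T^*M$ be the total space of the cotangent bundle, with $\Gm$ acting by dilations and $M\subset U$ the zero section. Let
$$S=H^0(U,\sO_U)=\bigoplus_{d\geq 0}H^0(M,\Sym^dT_M).$$
Assume that $S$ is finitely generated, and let $\hat S$ be its completion at the ideal $S_+$ of elements of positive degree. Let $X\to\Spec S$ be an equivariant projective morphism such that $X$ contains $U$ as an open subset, and let $H$ be a very ample line bundle on $X$. We set $\fX=X\otimes_S\hat S$, so $M$ is a closed subscheme of $\fX$.

\begin{definition}\label{def:tilting}
A tilting algebra is a coherent sheaf of associative $\sO_\fX$-algebras $\sA$ with the following properties.
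\begin{enumerate}
\item[(a)] We have $H^i(\fX,\sA)=0$ for $i>0$. For all $j\in\Z$ the right module $\sA\otimes H^j$ lies in the thick subcategory $\langle\sA\rangle$ of the derived category generated by $\sA$.
\item[(b)] The sheaf $\sA$ is locally free along $M$, and $\sA|_M\simeq\End(E)$ for a non-zero vector bundle $E$ on $M$.
\item[(c)] The Euler vector field of the $\Gm$-action lifts to a derivation $\nabla$ of $\sA$. The derivation induced on $\End(E)$ is the commutator with an endomorphism of $E$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:strat}
If a tilting algebra exists, the conclusion of Theorem \ref{thm:main} holds.
\end{proposition}

The closest earlier result is due to Kaledin \cite{Kal08}. He constructed tilting bundles on symplectic resolutions by quantisation in characteristic $p$, and deduced that the cohomology of the fibres is generated by algebraic cycles. His theorem requires a smooth total space. In our situation $\Spec S$ is a symplectic variety, but already for $V_5$ it has no symplectic resolution \cite{FL24}. We follow Kaledin's plan on a singular model $X$. The algebra $H^0(\fX,\sA)$ need not have finite global dimension, and Proposition \ref{prop:strat} shows that smoothness along $M$ is enough.

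We take $X$ to be the ample model of a polarisation $L$ of $M$. The canonical extension attached to $L$ gives a deformation of $X$. We use it to show that $X$ is smooth in codimension three, and to produce differential operators that lower the degree of $L$. Modulo $p$, the crystalline differential operators on $M$ (cf.\ \cite{BMR08}) then extend to an algebra on $X$ that satisfies (a), and this algebra lifts to characteristic zero. The use of Cohen--Macaulay sheaves to pass between a terminal symplectic variety and its smooth locus comes from work of Losev \cite{Los21,Los22}. The splitting argument in Lemma \ref{lem:split} follows Kubrak and Travkin \cite{KT21}.

\subsection{Future directions}
We do not obtain a classification. Our method also does not decide the following natural strengthening of Theorem \ref{thm:main}.

\begin{problem}
If $\PP(T_M)$ is of Fano type, does $M$ have a full exceptional collection? Is $M$ rational?
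\end{problem}

The examples of Corollary \ref{cor:example} are fibre spaces, so the next question remains open. A positive answer would extend Corollary \ref{cor:main} to all the manifolds concerned.

\begin{problem}
Let $M$ be a Fano manifold of Picard number one with big tangent bundle. Is $\PP(T_M)$ of Fano type?
\end{problem}

\section{Notation and first results}

We work over $\C$ unless another base is specified. Projectivisations are taken in the sense of Grothendieck. We write $n=\dim M$, and denote by $\pi:U\to M$ the projection, by $\alpha$ the Liouville form and by $\sigma=d\alpha$ the symplectic form. The word \emph{weight} always refers to the dilation action.

A \emph{symplectic variety} is a normal variety with a symplectic form on its smooth locus that extends to a regular form on a resolution. Equivalently, the smooth locus is symplectic and the singularities are rational Gorenstein \cite[Thm.6]{Nam01}. Such a variety has finitely many symplectic leaves, and every component of its singular locus has even codimension \cite[Thm.2.3]{Kal06}. We will also use the following three results.

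\begin{theorem}[{\cite[Thm.1.3]{FL24}}]\label{thm:FL}
If $\PP(T_M)$ is of Fano type, then $M$ is of Fano type, $S$ is finitely generated, $U\to\Spec S$ is birational, and $\sigma$ makes $\Spec S$ a symplectic variety.
\end{theorem}

\begin{theorem}[{\cite[Thm.1.8]{BK04}, \cite[Sect.2.3]{Los12}}]\label{thm:BK}
Let $N$ be a smooth symplectic variety with a $\Gm$-action for which the form has weight one. Assume $H^1(N,\sO_N)=H^2(N,\sO_N)=0$. Then $N$ has a graded quantisation. This is an equivariant sheaf $\mathcal Q$ of flat complete $\C[[\hbar]]$-algebras, with $\hbar$ of weight one, such that $\mathcal Q/\hbar\mathcal Q=\sO_N$ and the commutator induces the Poisson bracket.
\end{theorem}

\begin{theorem}[{Losev, \cite[Appendix]{ES10}}]\label{thm:ES}
Let $A$ be a non-negatively filtered $\C$-algebra such that $\gr A$ is commutative and finitely generated. If $\Spec\gr A$ is a finite union of symplectic leaves, then $A$ has only finitely many prime ideals.
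\end{theorem}

Finally let $G$ be a maximal Cohen--Macaulay sheaf on a variety $X$, and let $\iota:X^\circ\to X$ be an open subset whose complement has codimension at least four. The vanishing of local cohomology gives
\begin{equation}\label{eq:depth}
\iota_*\iota^*G=G,\qquad R^1\iota_*\iota^*G=0,\qquad H^i(X^\circ,G)=H^i(X,G)\ \text{ for } i\leq 2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:strat}]
Set $B=H^0(\fX,\sA)$. This is a finite $\hat S$-algebra with a derivation $\nabla$. It acts on $E$ from the left and on $E^*$ from the right.

\emph{Step 1. Consequences of (a).}
Let $G$ be a complex of quasi-coherent right $\sA$-modules. By (a) the complex
$$R\Gamma(G\otimes H^{-j})=R\Hom_\sA(\sA\otimes H^j,G)$$
is obtained from $R\Gamma(G)$ by finitely many shifts, cones and direct summands. Embed $\fX$ into a projective space over $\hat S$ by $H$. Beilinson's resolution of the diagonal shows that $G$ is zero, resp.\ bounded, as soon as $R\Gamma(G)$ is zero, resp.\ bounded.

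Since $R\Gamma(N\otimes^L_B\sA)=N$ for every complex $N$ of right $B$-modules, we get two conclusions. First, the natural map
\begin{equation}\label{eq:counit}
R\Gamma(G)\otimes^L_B\sA\longrightarrow G
\end{equation}
is an isomorphism. Second, $N\otimes^L_B\sA$ is bounded for every right $B$-module $N$. Now $E$ is locally a direct summand of $\sA\otimes\sO_M$, and $M$ is regularly embedded in $\fX$. So $E$ has finite Tor-dimension over $\sA$ by (b). Hence
\begin{equation}\label{eq:bounded}
\Tor^B_i(N,E)=0\quad\text{for } i\gg0.
\end{equation}

\emph{Step 2. The diagonal.}
Let $G$ be a coherent sheaf on $M$ with an $\sO_M$-linear right action of $B$. Let $\sT_i(G)$ be the quasi-coherent sheaf on $M\times M$ whose sections over a product $M_1\times M_2$ of affine open sets are
$$\Tor_i^B(G(M_1),E(M_2)).$$
Suppose that $G$ has an $\sO_M$-linear endomorphism satisfying the Leibniz rule with respect to $\nabla$. By (c) this is the case for $E^*$, and similarly for $E$. Compatible derivations define an automorphism of the triple $(G,B,E)$ over the dual numbers, so they induce an endomorphism of $\sT_i(G)$. We denote all these endomorphisms by $\nabla$.

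Apply \eqref{eq:counit} to the direct image of $E^*|_{M_1}$ and tensor with $E$ over $\sA$. This gives canonical isomorphisms
$$\sT_i(E^*)\simeq\Delta_*\Tor_i^{\sA}(E^*,E)\simeq\Delta_*\Tor_i^{\sO_\fX}(\sO_M,\sO_M)\simeq\Delta_*\textstyle\bigwedge^iT_M,$$
where $\Delta$ is the diagonal embedding. For the second isomorphism we use (b) and $E^*\otimes_{\End(E)}E=\sO_M$. The Euler field acts as the identity on the conormal bundle $T_M$ of the zero section. Hence $\nabla$ acts on $\sT_i(E^*)$ by the scalar $i$. Indicating generalised $0$-eigensheaves by a subscript $0$, we get
\begin{equation}\label{eq:diag}
[\sO_{\Delta_M}]=\sum_i(-1)^i[\sT_i(E^*)_0].
\end{equation}

\emph{Step 3. D\'evissage.}
The radical $J\subset B$ is the preimage of the radical of the finite-dimensional algebra $B/S_+B$. Since we are in characteristic zero, it is stable under $\nabla$. Thus the subsheaves $E^*J^r$ form a finite $\nabla$-stable filtration of $E^*$.

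The quotient $B/J$ is a product of matrix algebras, so its derivations are inner. Each graded piece of the filtration is therefore a finite sum of sheaves $G'\otimes_\C N$, with $G'$ coherent on $M$ and $N$ a simple $B$-module, on which $\nabla=\nabla_{G'}\otimes1+1\otimes\nabla_N$. We have
$$\sT_i(G'\otimes N)=G'\boxtimes\Tor_i^B(N,E).$$
This sheaf is coherent, and it vanishes for $i\gg0$ by \eqref{eq:bounded}. Decomposing both factors into generalised eigensheaves, we see that $\sT_i(G'\otimes N)_0$ is a finite sum of exterior products. The long exact sequences of the functors $\sT_i$ commute with $\nabla$, so \eqref{eq:diag} yields the statement.
\end{proof}

\section{Construction of a tilting algebra}

Throughout this section we assume that $\PP(T_M)$ is of Fano type, and we set $X_0=\Spec S$. Our goal is the following statement.

\begin{theorem}\label{thm:tilting}
There exists an equivariant projective birational morphism $X\to X_0$, with $U\subset X$ open, such that $\fX$ carries a tilting algebra.
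\end{theorem}

\subsection{Geometry of $T^*M$}
For a very ample line bundle $L$ on $M$ we set
$$R=\bigoplus_{j\geq0}R_j,\qquad R_j=H^0(U,\pi^*L^j)=\bigoplus_{d\geq 0}H^0(M,L^j\otimes\Sym^dT_M).$$

\begin{lemma}\label{lem:X}
The ring $R$ is finitely generated, and $X=\Proj R$ is a symplectic variety, birational over $X_0$. The sections in $H^0(M,L)$ have a common zero locus of codimension at least two in $X$, and its complement is $U$. We have $H^i(X,\sO_X)=0$ for $i>0$.
\end{lemma}

\begin{proof}
Choose a projective morphism $g:X_1\to X_0$ with $X_1$ smooth, such that $U\subset X_1$ is the complement of a simple normal crossings divisor $\sum G_i$. Every $G_i$ is $g$-exceptional. Indeed otherwise $g_*\sO(G_i)$ would have a section that does not belong to $S$, although it is regular on $U$. By Theorem \ref{thm:FL} the divisor of $\sigma^n$ is $\sum e_iG_i$ with $e_i\geq0$.

Run a minimal model program over $X_0$ for $K_{X_1}+\frac12\sum G_i\sim_\Q\sum(e_i+\frac12)G_i$, see \cite{BCHM10}. It does not modify $U$, and by the negativity lemma it contracts all the $G_i$. The result is a $\Q$-factorial klt variety $X_2\supset U$ with $K_{X_2}\sim0$, such that $X_2\setminus U$ has codimension at least two. Hence $R$ is the section ring of a divisor on $X_2$. Over $X_0$ a small multiple of this divisor is $\Q$-linearly equivalent to a klt boundary. By \cite{BCHM10} the ring $R$ is finitely generated, and the birational map $X_2\dashrightarrow X$ extracts no divisor.

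For $0\neq s\in H^0(M,L)$ the degree zero part of $R[s^{-1}]$ is the coordinate ring of the affine variety $\pi^{-1}(\{s\neq0\})$. So these open subsets of $X$ glue to $U$, and $X\setminus U$ contains no divisor. Thus $\sigma$ is symplectic on the smooth locus of the normal variety $X$. It extends to resolutions of $X$, since these are resolutions of $X_0$. The last statement holds because $X$ and $X_0$ have rational singularities.
\end{proof}

Replacing $L$ by a power, we assume that $R_1$ generates $R$ over $S$. We set $H=\sO_X(1)$, and we denote by $X^\circ$ the smooth locus of $X$.

\subsection{The canonical extension and differential operators}
Let $M^\times=\Spec_M\bigoplus_{j\in\Z}L^j$ be the punctured cone over $M$, and let $\theta$ be the vector field on $M^\times$ that acts on $L^j$ by $j$. The vector fields commuting with $\theta$ form the canonical extension
$$0\to\sO_M\xrightarrow{\ \theta\ }V\to T_M\to0$$
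attached to $c_1(L)$. For $j\in\Z$ let $A_j$ be the space of global differential operators $P$ on $M^\times$ with $[\theta,P]=jP$, filtered by the order. Taking symbols gives an inclusion
$$\gr A_j\subset\tilde R_j:=\bigoplus_{d\geq0}H^0(M,L^j\otimes\Sym^dV).$$
The kernel of the natural map $\tilde R_j\to H^0(U,\pi^*L^j)$ is $\theta\tilde R_j$.

\begin{proposition}\label{prop:lift}
For $j\geq0$ we have $\gr A_j=\tilde R_j$ and $\tilde R_j/\theta\tilde R_j=R_j$.
\end{proposition}

\begin{proof}
By induction on the order, it suffices to show that $\gr A_j\to R_j$ is surjective. The manifold $M$ is of Fano type, hence rationally connected. So the sheaves of twisted differential operators $D_c$ on $M$ are parametrised by $c\in\mathfrak c:=H^2(M,\C)=\Pic(M)\otimes\C$, see \cite[Sect.2]{BB93}. Let us call $c$ \emph{good} if, for all $j\geq0$, every homogeneous element of $R_j$ is the symbol of a global section of $L^j\otimes D_c$.

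\emph{Step 1. Good classes are Zariski dense.}
Let $X'\to X$ be an equivariant crepant $\Q$-factorial terminalisation, and let $N\supset U$ be its smooth locus. The singular locus of $X'$ has codimension at least three, hence at least four. By Kawamata--Viehweg vanishing over $X_0$ and \eqref{eq:depth}, we have for $j\geq0$
$$H^0(N,H^j)=R_j,\qquad H^1(N,H^j)=H^2(N,H^j)=0.$$
Let $\mathcal Q$ be a graded quantisation of $N$, given by Theorem \ref{thm:BK}. Let $\mathcal Q_d$ be the weight $d$ part of $\pi_*(\mathcal Q|_U)$. Then $\mathcal Q_0=\sO_M$ and $\mathcal Q_d/\hbar\mathcal Q_{d-1}=\Sym^dT_M$. Hence the direct limit of the $\mathcal Q_d$ along $\hbar$ is a sheaf of twisted differential operators $D_{c_0}$.

Let $G\in\Pic(M)$, and extend $\pi^*G$ to an equivariant line bundle $G_N$ on $N$. Since $H^2(N,\sO_N)=0$, the line bundles $G_N$ and $G_N\otimes H^j$ lift order by order to equivariant locally free right $\mathcal Q$-modules $\mathcal G$ and $\mathcal G'$ (cf.\ \cite[Sect.5.1]{BPW16}). The sheaf $\mathcal Hom_{\mathcal Q}(\mathcal G,\mathcal G')$ is a flat deformation of $H^j$. As $H^1(N,H^j)=0$, every element of $R_j$ of weight $d$ lifts to a homomorphism $\mathcal G\to\mathcal G'$ of weight $d$.

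Over $U$ these two modules are generated by their weight zero parts $G$ and $L^j\otimes G$. So the lift defines a section of order at most $d$ of
$$L^j\otimes G\otimes D_{c_0}\otimes G^{-1}=L^j\otimes D_{c_0+c_1(G)}$$
with the given symbol. Thus all the classes in $c_0+\Pic(M)$ are good.

\emph{Step 2. Interpolation.}
Let $\mathbb D$ be the sheaf on $M$ of invariant differential operators on the universal torsor. Locally it is $D_M\otimes\C[\mathfrak c]$, and its fibre at $c\in\mathfrak c$ is $D_c$. The subsheaf of $L^j\otimes\mathbb D$ of operators of order at most $d$ has a filtration $\mathcal F_0\subset\dots\subset\mathcal F_d$ by the order along $M$, with
$$\mathcal F_i/\mathcal F_{i-1}=L^j\otimes\Sym^iT_M\otimes\C[\mathfrak c]_{\leq d-i}.$$
The obstruction to lifting a section of $\mathcal F_d/\mathcal F_i$ to $\mathcal F_d/\mathcal F_{i-1}$ is thus a polynomial on $\mathfrak c$ with values in $H^1(M,L^j\otimes\Sym^iT_M)$. If $c$ is good, every section of $L^j\otimes(D_c^{\leq d}/D_c^{\leq i})$ lifts to $L^j\otimes D_c^{\leq d}$, so the polynomial vanishes at $c$. By Step 1 it is zero.

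Hence every section of $L^j\otimes\Sym^dT_M$ lifts to $\mathcal F_d$. Restricting the lift to the line $\C\,c_1(L)\subset\mathfrak c$ gives the required element of $A_j$.
\end{proof}

Set $\tilde R=\bigoplus_{j\geq0}\tilde R_j$. By Proposition \ref{prop:lift} this ring is finitely generated, and it is generated by $\tilde R_1$ over $\tilde R_0$. The variety $\sX=\Proj\tilde R$ carries the flat function $\theta$ with zero fibre $X$. Every nonempty closed subset of $\sX$ that is stable under dilations meets $X$, because $\tilde R_0$ is positively graded. So $\sX$ has rational Gorenstein singularities by \cite{Elk78}. For the same reason, the open subset $\Spec_M\Sym V\subset\sX$ has a complement of codimension at least two. Note that the fibre of this open subset over $\theta=1$ is $Z_M$.

Let $\sY=\Spec\tilde R\setminus V(\tilde R_1)$ be the principal $\Gm$-bundle over $\sX$ associated with $\sO_\sX(1)$. It contains $T^*M^\times$ with a complement of codimension at least two, so it is a symplectic variety of dimension $2n+2$. The function $\theta$ is the moment map of the principal action.

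\begin{proposition}\label{prop:geom}
\begin{enumerate}
\item[(a)] The singular locus of $X$ has codimension at least four.
\item[(b)] The module $\tilde R_1[\theta^{-1}]$ is invertible over $\tilde R_0[\theta^{-1}]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The sections in $H^0(M,L)$ define a morphism $g$ from $\sY$ to the affine cone over $M$, with $\sY\setminus g^{-1}(0)=T^*M^\times$. Suppose that the singular locus of $\sY$ has a component $\Sigma$ of codimension two. Then $\Sigma$ is also a component of $g^{-1}(0)$. Near a general point of $\Sigma$ the variety $\sY$ is the quotient of a ball $\mathbb B\subset\C^{2n+2}$ by a finite group, which acts freely outside its fixed locus $\Sigma'$. The symplectic form extends to an invariant symplectic form $\sigma'$ on $\mathbb B$. Its restriction to the $2n$-dimensional fixed locus $\Sigma'$ is therefore nondegenerate.

Let $g'$ be the pull-back of $g$ to $\mathbb B$, so $g'^{-1}(0)=\Sigma'$. Choose a holomorphic arc $\gamma(\tau)$ in $\mathbb B$ that meets $\Sigma'$ exactly at $\tau=0$. Let $\Gamma$ be the closure of
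$$\{(y,\tau)\mid \tau\neq0,\ g'(y)=g'(\gamma(\tau))\}.$$
The fibres of $\Gamma$ over $\tau\neq0$ are Lagrangian, so $\sigma'\wedge d\tau/\tau=0$ on a resolution of $\Gamma$. Taking residues, we see that the fibre over $\tau=0$ is isotropic. This fibre is nonempty, has dimension $n+1$ and is contained in $\Sigma'$, a contradiction.

Hence the singular locus of $\sY$ has codimension at least four. Since the principal action is free, $\theta$ is a submersion on the smooth locus of $\sY$. So the singular locus of $X=\{\theta=0\}/\Gm$ has codimension at least three. As $X$ is symplectic, the codimension is at least four.

(b) The Liouville form of $T^*M^\times$, divided by $\theta$, is a connection on the principal bundle $\sY\to\sX$ over $\{\theta\neq0\}$. It is defined outside codimension two. By \cite[Thm.1.4]{GKKP11} the local connection forms extend to a resolution. Thus $\sO_\sX(1)$ has degree zero on every complete curve in $\{\theta\neq0\}$. Since it is ample, there are no such curves. So $\sX\to\Spec\tilde R_0$ is finite over $\{\theta\neq0\}$. We conclude because $H^0(\sX,\sO_\sX(j))=\tilde R_j$ for $j=0,1$.
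\end{proof}

\begin{proposition}\label{prop:b}
There are a non-zero polynomial $b$ and finitely many operators $P_i\in A_1$ and $Q_i\in A_{-1}$ such that
\begin{equation}\label{eq:b}
\sum_iP_iQ_i=b(\theta).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Every homomorphism of right $A_0$-modules $\phi:A_1\to A_0$ is left multiplication by an element of $A_{-1}$.}
Since $\gr A_1$ has rank one over $\gr A_0$, a comparison of Hilbert functions shows that any two elements of $A_1$ are linearly dependent over $A_0$. Let $0\neq s\in H^0(M,L)$ and $0\neq P\in A_1$, and choose non-zero $a,a'\in A_0$ with $Pa=sa'$. Then $\phi(P)a=\phi(s)s^{-1}Pa$, hence $\phi(P)=\phi(s)s^{-1}P$. The operator $\phi(s)s^{-1}$ is therefore independent of $s$, so it is regular on $M^\times$.

\emph{Step 2. Lifting homomorphisms.}
Let $\mathbf A_0$ and $\mathbf A_1$ be the Rees modules of $A_0$ and $A_1$, with parameter $\hbar$. We view $\theta$ as a central element of degree one of $\mathbf A_0$. Set $\mathbf E=\Ext^1_{\mathbf A_0}(\mathbf A_1,\mathbf A_0)$. We have an exact sequence
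$$\Hom_{\mathbf A_0}(\mathbf A_1,\mathbf A_0)\to\Hom_{\tilde R_0}(\tilde R_1,\tilde R_0)\to\mathbf E\xrightarrow{\ \hbar\ }\mathbf E\to\Ext^1_{\tilde R_0}(\tilde R_1,\tilde R_0).$$
By Proposition \ref{prop:geom}(b) the last term is killed by some $\theta^r$, so $\theta^r\mathbf E\subset\hbar\mathbf E$. The same inclusion then holds for the $\hbar$-torsion submodule of $\mathbf E$. Since $\mathbf E$ is Noetherian, this submodule is killed by a power of $\hbar$, hence by a power of $\theta$. So a power of $\theta$ kills the cokernel of the first map.

Using Proposition \ref{prop:geom}(b) again, we find homogeneous $u_i\in\tilde R_1$ and homogeneous $\phi_i$ in the image of the first map such that $\sum\phi_i(u_i)$ is a power of $\theta$. By Step 1, the two-sided ideal $I=A_1A_{-1}\subset A_0$ contains an operator whose symbol is this power of $\theta$.

\emph{Step 3. Conclusion.}
By Step 2 the support of $\gr(A_0/I)$ is a Poisson subvariety of $X_0$, hence a finite union of symplectic leaves. By Theorem \ref{thm:ES} the algebra $A_0/I$ has finitely many maximal ideals. Suppose that $\theta$ is transcendental in $A_0/I$. This algebra has countable dimension, so $\theta-c$ is invertible for at most countably many $c\in\C$. The remaining central elements $\theta-c$ lie in pairwise distinct maximal ideals, a contradiction. So $I$ contains a non-zero polynomial in $\theta$.
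\end{proof}

\subsection{Reduction modulo $p$}
We first fix some data in characteristic zero. Starting from $K_0=\sO_X$, choose for $1\leq l\leq 2n+1$ an integer $m_l>0$ and an exact sequence of vector bundles
\begin{equation}\label{eq:res}
0\to K_l\to(H^{-m_l})^{\oplus r_l}\to K_{l-1}\to0,\qquad H^1(X,K_{l-1}\otimes H^{m_l})=0,
\end{equation}
where the surjection is given by homogeneous sections. Set $m=\max m_l$. Choose $\lambda\in\Z$ such that $b(\lambda+j)\neq0$ for $1\leq j\leq m$.

Let $\Lambda\subset\C$ be a finitely generated subring, smooth over $\Z$, in which these $m$ values are units. We assume that $M$, $L$, $R$, the sequences \eqref{eq:res} and the identity \eqref{eq:b} are defined over $\Lambda$, with flat models. We also assume that finitely many generators of $R$ lift to differential operators on $M^\times$ defined over $\Lambda$, which is possible by Proposition \ref{prop:lift}. Differential operators over $\Lambda$ are understood in the crystalline sense, i.e.\ without divided powers.

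Choose a homomorphism $\Lambda\to k=\overline{\mathbb F}_p$. Having localised $\Lambda$ beforehand, we can assume the following: $S_k$ and $X_k$ are normal and integral, $X_k$ is Cohen--Macaulay, and the bounds on codimensions and the vanishing statements in Lemma \ref{lem:X}, Proposition \ref{prop:geom}(a) and \eqref{eq:res} hold over $k$. We denote by $F$ the absolute Frobenius.

Let $D$ be the sheaf of crystalline differential operators on the line bundle $L^\lambda$ over $M_k$. The $p$-curvature identifies its centre with $\pi_*\sO_{U_k}$, and $D$ is an Azumaya algebra on $U_k$ \cite[Thm.2.2.3]{BMR08}. Here we identify $U_k$ with its Frobenius twist as a scheme.

\begin{proposition}\label{prop:D}
The algebra $D$ extends to a coherent algebra $\sD$ on $X_k$ which is maximal Cohen--Macaulay, and Azumaya over $X^\circ_k$. We have $H^i(X_k,\sD)=0$ for $i>0$ and $\sD\otimes H^j\in\langle\sD\rangle$ for all $j\in\Z$.
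\end{proposition}

\begin{proof}
\emph{Step 1. The extension.}
For $j\in\Z$ the Rees module of the right $D$-module $L^j\otimes D$ is a vector bundle on $U_k\times\mathbb A^1$. Its restriction to $\hbar=0$ is $F_*\pi^*L^j$. Let $\bD_j$ be its direct image on $X_k\times\mathbb A^1$. This is a coherent torsion-free right module over the algebra $\bD_0$, and $\bD_{j+p}=\bD_j\otimes H$. It is equivariant for the action $t\cdot(x,\hbar)=(t^px,t\hbar)$. Every nonempty invariant closed subset meets $\{\hbar=0\}$, so open conditions on equivariant sheaves can be tested along $\hbar=0$.

The natural map $\bD_j/\hbar\bD_j\to F_*H^j$ is injective. For $i\gg0$ the sheaf $F_*H^j\otimes H^i$ is generated by $R_{j+pi}\otimes k$. These sections lift to $\bD_{j+pi}$, since products of the chosen operators on $M^\times$ can be specialised to $\theta=\lambda$. Hence
\begin{equation}\label{eq:fibre}
\bD_j/\hbar\bD_j=F_*H^j.
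\end{equation}
It follows that $\bD_j$ is Cohen--Macaulay and locally projective over $\bD_0$. The graded Nakayama lemma gives $H^i(\bD_0)=0$ for $i>0$.

Let $\sD_j$ be the restriction of $\bD_j$ to $\hbar=1$, and set $\sD=\sD_0$. Then $\sD_j$ is maximal Cohen--Macaulay and $\sD$ has no higher cohomology. Over $X_k^\circ$ the sheaf $\sD$ is locally free, so the locus where it is not Azumaya is a divisor. This divisor does not meet $U_k$, hence it is empty.

\emph{Step 2. We have $\sD_j\in\langle\sD\rangle$ for $0\leq j\leq m$.}
Left multiplication by $P_i$ and $Q_i$ defines homomorphisms of right modules $\sD_{j-1}\to\sD_j$ and $\sD_j\to\sD_{j-1}$ over $U_k$. They extend to $X_k$ by reflexivity. By \eqref{eq:b} the sum $\sum P_iQ_i$ acts on $\sD_j$ as the unit $b(\lambda+j)$, for $1\leq j\leq m$. So $\sD_j$ is a direct summand of a finite sum of copies of $\sD_{j-1}$.

\emph{Step 3. We have $\sD_j\in\langle\sD\rangle$ for $j>m$.}
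We deform the sequences \eqref{eq:res}, starting from $\mathbf K_0=\bD_j$. Suppose that $\mathbf K_{l-1}$ is an equivariant locally projective $\bD_0$-module with reduction $F_*(K_{l-1}\otimes H^j)$. By \eqref{eq:fibre} the sheaf $\mathcal Hom_{\bD_0}(\bD_{j-m_l},\mathbf K_{l-1})$ has reduction $F_*(K_{l-1}\otimes H^{m_l})$. So its first cohomology vanishes by the graded Nakayama lemma. Hence the surjection in \eqref{eq:res} lifts to an equivariant map $\bD_{j-m_l}^{\oplus r_l}\to\mathbf K_{l-1}$. This map is surjective, and we let $\mathbf K_l$ be its kernel.

Restricting to $\hbar=1$ we obtain an exact sequence
$$0\to\mathcal K\to\sD_{j-m_{2n+1}}^{\oplus r_{2n+1}}\to\dots\to\sD_{j-m_1}^{\oplus r_1}\to\sD_j\to0.$$
Its class lies in $H^{2n+1}(X_k,\mathcal Hom_\sD(\sD_j,\mathcal K))=0$. Thus, in the derived category, $\sD_j$ is a direct summand of the complex formed by the middle terms. Since $0\leq j-m_l<j$, the claim follows by induction.

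In particular $\sD\otimes H^j=\sD_{pj}\in\langle\sD\rangle$ for $j\geq0$. The Koszul complex of a generating set of sections of $H$ extends this to all $j\in\Z$.
\end{proof}

Let $\hat S_k$ be the completion of $S_k$ at the vertex. Denote by $\fX_k$ and $\fX_k^\circ$ the base changes of $X_k$ and $X_k^\circ$ to $\hat S_k$. The scheme $\fX_k^\circ$ is regular and integral. By \eqref{eq:depth} and flat base change we have
\begin{equation}\label{eq:van}
H^1(\fX_k^\circ,\sD)=H^2(\fX_k^\circ,\sD)=0.
\end{equation}

\begin{lemma}\label{lem:split}
There is a vector bundle $\sE_1$ on $\fX_k^\circ$ such that $\sD|_{\fX_k^\circ}\simeq\End(\sE_1)$.
\end{lemma}

\begin{proof}
Since $\fX_k^\circ$ is regular, it suffices to split $\sD$ over its function field $K$. Let $Z^1$ denote the closed one-forms and $C$ the Cartier operator. By Kato's theorem \cite[Thm.9.2.4]{GS06}, the $p$-torsion of the Brauer group of $K$ is the cokernel of $1-C:Z^1_K\to\Omega^1_K$. The form $u\,dv/v$ corresponds to the cyclic algebra $[u,v)$. In local coordinates $(x_i,\xi_i)$ on $U_k$, the identity $(x\partial)^p-x\partial=x^p\partial^p$ shows that $D$ is, up to passing to the opposite algebra, the tensor product of the algebras $[x_i\xi_i,x_i)$. So its class is that of $\pm\alpha$.

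The form $\alpha_0:=\alpha$ is regular on $X_k^\circ$ and has weight one. By \eqref{eq:depth} we have $H^1(X_k^\circ,\sO)=H^2(X_k^\circ,\sO)=0$, so $H^1(X_k^\circ,F_*\sO/\sO)=0$. Hence
$$C:H^0(X_k^\circ,F_*Z^1)\to H^0(X_k^\circ,\Omega^1)$$
is surjective. We can thus choose closed forms $\alpha_i$ of weight $p^i$ with $C\alpha_i=\alpha_{i-1}$ for $i\geq1$.

Both spaces of sections are finite graded $S_k$-modules. Frobenius is finite, so base change to $\hat S_k$ commutes with forming $\Omega^1$, $Z^1$ and $C$. Therefore $\beta=-\sum_{i\geq1}\alpha_i$ converges to a closed form on $\fX_k^\circ$, and $\beta-C\beta=\alpha$.
\end{proof}

\subsection{Return to characteristic zero}

\begin{proof}[Proof of Theorem \ref{thm:tilting}]
Let $W$ be the ring of Witt vectors of $k$. Since $\Lambda$ is smooth over $\Z$, the map $\Lambda\to k$ lifts to $W$. Sending \'etale coordinates to algebraically independent elements, we can take the lift to be injective. The inclusion $\Lambda\subset\C$ then extends to an embedding $W\subset\C$. Let $\hat S_W$ be the completion of $S_W$ at $(p,S_+)$, and set $\fX_W=X_W\otimes_{S_W}\hat S_W$.

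\emph{Step 1. Lifting the algebra.}
By \eqref{eq:van} the bundle $\sE_1$ lifts successively to vector bundles $\sE_r$ on $\fX^\circ_W\otimes W/p^r$. By d\'evissage $H^1(\End\sE_r)=0$, and the maps $H^0(\End\sE_{r+1})\to H^0(\End\sE_r)$ are surjective. The lifts of the Euler vector field to $\sE_r$ form a torsor under $\End\sE_r$. So we can choose a compatible system of such lifts.

Let $\sA_r$ be the direct image of $\End\sE_r$ on $\fX_W\otimes W/p^r$. By \eqref{eq:depth} this algebra is coherent and flat over $W/p^r$, with $\sA_1=\sD$ and $\sA_{r+1}/p^r=\sA_r$. Grothendieck's existence theorem gives a coherent $W$-flat algebra $\sA_W$ on $\fX_W$. It also gives a derivation of $\sA_W$ lifting the Euler field, since a first order operator is a splitting of an extension of coherent sheaves.

The sheaf $\sA_W$ is locally free along $M_k$, hence along the proper scheme $M_W$. The Euler field vanishes on $M_W$, so its lifts to $\sE_r$ induce endomorphisms of $\sE_r|_M$. These data algebraise to a vector bundle with an endomorphism on $M_W$. Thus properties (b) and (c) of Definition \ref{def:tilting} hold over $W$.

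\emph{Step 2. Lifting property (a).}
By Nakayama's lemma $\sA_W$ has no higher cohomology. So $B_W=H^0(\sA_W)$ is a finite $\hat S_W$-algebra which is a flat lift of $H^0(\fX_k,\sD)$. For $j\in\Z$ set $N=R\Gamma(\sA_W\otimes H^j)$. By Proposition \ref{prop:D} the derived reduction of $N$ modulo $p$ is perfect, and the natural map
$$N\otimes^L_{B_W}\sA_W\to\sA_W\otimes H^j$$
becomes an isomorphism modulo $p$. As $p$ lies in the radical of $B_W$, the complex $N$ is perfect. As every closed point of $\fX_W$ has characteristic $p$, the map is an isomorphism. Hence $\sA_W\otimes H^j\in\langle\sA_W\rangle$.

Finally the homomorphism $\hat S_W\to\hat S$ is flat, by the local criterion applied to the ideal $S_+$. It is compatible with the Euler fields. So the pull-back of $\sA_W$ to $\fX$ is a tilting algebra.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
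By Theorem \ref{thm:tilting} there is a tilting algebra, so Proposition \ref{prop:strat} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The diagonal acts as the identity, so Theorem \ref{thm:main} gives
$$x=\sum_i\chi(x\cdot a_i)\,b_i\qquad\text{for all } x\in K_0(M).$$
Hence $K_0(M)$ is free of finite rank and injects into $K^0_{\rm top}(M)$. The same formula holds in topological $K$-theory, with $\chi$ the push-forward to a point. This proves (a).

Applying the Chern character and taking the part of codimension $n$, we get $[\Delta_M]=\sum u_i\times v_i$ in $CH^n(M\times M)_\Q$. We can assume that the $u_i$ and $v_i$ are homogeneous and that the $v_i$ are linearly independent. Then $x=\sum\deg(x\cdot u_i)v_i$ holds both in $CH^*(M)_\Q$ and in $H^*(M,\Q)$. So the cycle map is bijective, and $\deg(v_l\cdot u_i)=\delta_{il}$. The classes $u_i\times v_i$ are therefore orthogonal projectors, each defining a power of the Lefschetz motive. This proves (b), and (c) follows.
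\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:example}]
Let $N$ be a projective manifold with an ample line bundle $G$. Set $N'=\PP(\sO_N\oplus G)$ and $M=N'\times\PP^2$. The line bundle $T_{N'/N}$ is defined by the sum of the two natural sections, one of which is a big divisor. So $T_{N'}$ contains a big line bundle and is big. Bigness of the tangent bundle means that the cotangent bundle is birational to its affinisation \cite[Thm.1.3]{FL24}, so $T_M$ is big as well. The vector fields on $\PP^2$ generate the tautological bundle of $\PP(T_M)$ outside a subset of codimension two. Hence $T_M$ is nef in codimension one.

If $N$ is a smooth cubic threefold and $G=\sO_N(1)$, then $M$ is Fano and $H^3(M,\Q)\neq0$. By Corollary \ref{cor:main}, no canonical extension of $M$ has a weak Fano model.
\end{proof}

\end{document}
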